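\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red!45!black,citecolor=blue!45!black]{hyperref}
\usepackage{xcolor}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inj}[1]{\lVert #1\rVert}
\newcommand{\st}[1]{\lVert #1\rVert_{\star}}
\newcommand{\fro}[1]{\lVert #1\rVert_{F}}
\newcommand{\hs}{h_{\mathrm{Sep}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\E}{\mathbf{E}}

\title{\bf Two Copies Suffice:\\ Maxima of Tensor Powers on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

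\begin{document}
\maketitle

\begin{abstract}
\noindent
For an order-$d$ tensor $T$, let
\[
\inj{T}:=\max_{\|x_1\|=\dots=\|x_d\|=1}|\ip{T}{x_1\otimes\dots\otimes x_d}|
\]
be its maximum over unit vectors. For $d\ge3$ this quantity is not multiplicative under tensor products. A random $\pm1$ tensor in dimension $n$ has $\inj T=O_d(\sqrt n)$, yet $\inj{T\otimes T}\ge n^{d/2}$. We show that pairing a tensor with its complex conjugate is the worst that can happen.
\begin{itemize}
\item All tensors of a common order satisfy
\[
\inj{T_1\otimes\dots\otimes T_N}\ \le\ \prod_{j=1}^N\inj{T_j\otimes\ov{T_j}}^{1/2}.
\]
In particular, $\inj{T^{\otimes r}}=\inj{T\otimes T}^{r/2}$ for every real tensor $T$ and every even $r$.
\item Every tensor has $\inj{T^{\otimes r}}^{1/r}\le n^{d/4-1/2}\inj T$. This factor is optimal up to a constant depending on $d$. It is the factor by which low-degree Sum of Squares certificates overestimate the maximum of a \emph{random} tensor.
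\item Parallel repetition holds for every verifier with unentangled quantum provers: soundness $s$ becomes at most $s^{N/2}$ after $N$ repetitions, and the exponent is optimal. This answers the weak multiplicativity question of Harrow and Montanaro.
\item For every integer $p\ge2$ and for $p=\infty$, the minimum output R\'enyi $p$-entropy is additive on channels of the form $\Phi\otimes\ov\Phi$. This is the R\'enyi version of Hastings' two-copy additivity conjecture at these orders.
\end{itemize}
\end{abstract}

\section{Introduction}

The largest singular value of a matrix has two convenient properties. It can be computed efficiently, and it is multiplicative: $\inj{A\otimes B}=\inj A\inj B$. Both properties fail for the maximum $\inj T$ of a tensor of order $d\ge3$ over unit vectors.

Bhattiprolu, Guruswami and Lee~\cite{BGL17} studied the first failure for random tensors. A tensor $T$ with i.i.d.\ $\pm1$ entries has $\inj T=O_d(\sqrt n)$ with high probability~\cite{TS14}. The basic spectral and Sum of Squares (SoS) certificates only prove a bound of about $n^{d/4}$. They showed that degree-$q$ SoS reduces the ratio between the two to $(\widetilde O(n)/q)^{d/4-1/2}$.

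This paper concerns the second failure, which occurs at the same value $n^{d/4}$. View $T\otimes T$ as an order-$d$ tensor in dimension $n^2$, and put the unit vector $n^{-1/2}\sum_ie_i\otimes e_i$ into each of its $d$ legs. The result is $n^{-d/2}\fro T^2=n^{d/2}$. So two copies of $T$ can be made to behave as if each had maximum $n^{d/4}$.

Can three copies, or a thousand, do better still? For a general tensor, the vector in each leg of $T^{\otimes r}$ may be entangled across the copies in an arbitrary way, and the growth rate $\lim_r\inj{T^{\otimes r}}^{1/r}$ is defined by an optimization over unboundedly many variables. This rate is the limit of what any certificate compatible with tensor products can prove. In quantum information theory it governs parallel repetition for unentangled provers, the regularized minimum output R\'enyi entropies of channels, and the asymptotic geometric measure of entanglement~\cite{HM13,Mon13,ZCH10}. To our knowledge it was not even known that the rate of a general two-prover test stays away from $1$ by an amount independent of the dimension.

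We determine this rate for every real tensor. Two copies already attain it.

\subsection{Our Results}

Tensors and vectors are complex, $\ov T$ is the entrywise conjugate of $T$, and products of tensors are taken leg by leg. Define
\[
\st T:=\inj{T\otimes\ov T}^{1/2}.
\]

\medskip\noindent\textbf{Products of Arbitrary Tensors.}

\begin{theorem}\label{thm:main}
For all $d,N\ge1$ and all order-$d$ tensors $T_1,\dots,T_N$,
\[
\inj{T_1\otimes\dots\otimes T_N}\ \le\ \st{T_1}\cdots\st{T_N}.
\]
Consequently $\st{S\otimes T}=\st S\st T$ for all $S,T$ of the same order. If $T$ is real, then $\inj{T^{\otimes r}}=\st T^{\,r}$ for every even $r$, and $\lim_r\inj{T^{\otimes r}}^{1/r}=\st T$.
\end{theorem}

\begin{remark}
For a real tensor, restricting to real vectors changes the maximum by a factor of at most $2^{d/2}$, so the limit is unchanged. For a real symmetric tensor, Banach's theorem~\cite{Ban38} further allows us to take $x_1=\dots=x_d$. So $\st T$ is also the growth rate of the maximum absolute value of the polynomial $\ip{T^{\otimes r}}{x^{\otimes d}}$ on the real sphere.
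\end{remark}

\medskip\noindent\textbf{Certificates that Tensorize.}
Call a function $B$ on order-$d$ tensors a \emph{tensorizing certificate} if
\[
B(T)\ge\inj T,\qquad B(\ov T)=B(T),\qquad B(S\otimes T)\le B(S)B(T).
\]
The operator norm of a fixed matrix flattening is an example. With one leg on one side, it overestimates $\inj T$ by at most $n^{d/2-1}$. The best tensorizing certificate halves this exponent, and so it does as well on every tensor as the basic SoS relaxation does on random ones.

\begin{theorem}\label{thm:cert}
Let $d\ge2$. The function $\st\cdot$ is a tensorizing certificate, and every tensorizing certificate $B$ satisfies $B(T)\ge\st T$ for all $T$. For every $T\in(\C^n)^{\otimes d}$,
\[
n^{-d/4}\fro T\ \le\ \st T\ \le\ n^{d/4-1/2}\,\inj T .
\]
For a random $\pm1$ tensor, both inequalities are tight up to factors depending only on $d$, with high probability.
\end{theorem}

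\medskip\noindent\textbf{Unentangled Provers.}
For a positive semidefinite operator $M$ on $V_1\otimes\dots\otimes V_k$, let $\hs(M)$ be the maximum of $\ip x{Mx}$ over unit product vectors $x=x_1\otimes\dots\otimes x_k$. When $M\preceq I$, this is the best acceptance probability of $k$ unentangled provers against the test $M$. In a product of tests, each prover may entangle its own registers freely. We write $\kl(a\|s)=a\log\frac as+(1-a)\log\frac{1-a}{1-s}$, and all logarithms are natural.

\begin{theorem}\label{thm:rep}
For all $k$ and all positive semidefinite $k$-party operators $M_1,\dots,M_N$,
\[
\hs(M_1\otimes\dots\otimes M_N)\ \le\ \prod_j\hs(M_j\otimes\ov{M_j})^{1/2}\ \le\ \prod_j\hs(M_j^2)^{1/2}.
\]
In particular, let $0\preceq M\preceq I$ and $s=\hs(M)$. Then $\hs(M^{\otimes N})\le s^{N/2}$, and the exponent $1/2$ cannot be increased. For $s\le a\le1$, unentangled provers pass at least $aN$ of $N$ parallel copies of the test with probability at most $\exp(-\frac N2\kl(a\|s))$.
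\end{theorem}

Let $\mathrm{Sep}$ be the set of separable states. Let $E_R(\rho)=\min_{\sigma\in\mathrm{Sep}}D(\rho\|\sigma)$ be the relative entropy of entanglement, and let $E_R^\infty(\rho)=\lim_NE_R(\rho^{\otimes N})/N$. For bipartite states, $E_R^\infty$ is a lower bound on the entanglement cost~\cite{VP98,HHT01}.

\begin{theorem}\label{thm:ent}
Every state $\rho$, in any dimension, satisfies
\[
E_R^\infty(\rho)\ \ge\ \Big(\min_{\sigma\in\mathrm{Sep}}\tfrac12\|\rho-\sigma\|_1\Big)^2 .
\]
The antisymmetric state $\alpha_n$ on $\C^n\otimes\C^n$, $n\ge2$, has $E_R^\infty(\alpha_n)=\frac12\log\frac{2n}{n-1}$.
\end{theorem}

\medskip\noindent\textbf{Quantum Channels.}
Let $H_p(\Phi)$ be the minimum R\'enyi $p$-entropy of an output of the channel $\Phi$. Let $\ov\Phi$ be the channel whose Kraus operators are the conjugates of those of $\Phi$.

\begin{theorem}\label{thm:chan}
Let $p\ge2$ be an integer or $p=\infty$. For all channels $\Phi_1,\dots,\Phi_N$,
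\[
H_p(\Phi_1\otimes\dots\otimes\Phi_N)\ \ge\ \frac12\sum_jH_p(\Phi_j\otimes\ov{\Phi_j})\ \ge\ \frac12\sum_jH_p(\Phi_j).
\]
Hence $H_p$ is additive on channels of the form $\Phi\otimes\ov\Phi$. For every real $p>1$, the left-hand side is at least $\frac{p-1}{2p}\sum_jH_p(\Phi_j)$.
\end{theorem}

\begin{remark}
We do not prove two-copy additivity for the von Neumann entropy ($p=1$), which is the form in which Hastings stated his conjecture, nor for non-integer $p$. For a non-real tensor, we determine the growth rate of $T\otimes\ov T$, and only bound that of $T$. We also give no efficient algorithm for computing $\st T$.
\end{remark}

\subsection{Related Work}

\noindent\textbf{Lower Bounds.}
Werner and Holevo~\cite{WH02} showed that $H_p$ is not additive for large $p$, which includes the failure of multiplicativity for order-$3$ tensors. Hayden and Winter~\cite{HW08} gave, for every $p>1$, channels with $H_p(\Phi\otimes\ov\Phi)\le(1+o(1))H_p(\Phi)$. So the factor $\frac12$ in Theorem~\ref{thm:chan} is optimal. Hastings~\cite{Has09} disproved additivity for $p=1$, and conjectured that it holds for channels of the form $\Phi\otimes\ov\Phi$. The antisymmetric subspace gives explicit violations~\cite{VW01,GHP10}. Zhu, Chen and Hayashi~\cite{ZCH10} showed that violations are typical for real tensors. All of these examples pair an object with its conjugate.

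\medskip\noindent\textbf{Upper Bounds.}
Multiplicativity is known for special classes, including tensors with non-negative entries~\cite{ZCH10} and separable tests $M$~\cite{HM13}. Harrow and Montanaro~\cite{HM13} reduced the error of $\mathsf{QMA}(2)$ by modifying the verifier so that its test is separable. They left open whether a weak form of multiplicativity holds for all tests.

The closest results to ours are the following. Montanaro~\cite{Mon13} proved weak multiplicativity for \emph{random} subspaces, with exponent $\frac12-o(1)$ in a range of parameters, by bounding a partial transpose. Lancien and Winter~\cite{LW17} proved that $\hs(M^{\otimes N})$ decays exponentially for every test with $\hs(M)<1$, at a rate that degrades with the dimension. Fukuda and Nechita~\cite{FN18} showed that products of maximally entangled pairs are asymptotically optimal for random orthogonal channels within a restricted class of inputs.

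The general lower bounds on $E_R^\infty$ in~\cite{Pia09,BCY11} use distances defined by restricted measurements. These can be smaller than the trace distance by a factor growing with the dimension. For the antisymmetric state, Christandl, Schuch and Winter~\cite{CSW12} proved $E_R^\infty(\alpha_n)\ge\frac12\log\frac43$. The upper bound in Theorem~\ref{thm:ent} is the two-copy computation of Vollbrecht and Werner~\cite{VW01}.

\medskip\noindent\textbf{Certificates for maxima of tensors.}
Bounds of about $n^{d/4}$ for random tensors were certified in~\cite{MR14,HSS15}, and the trade-off with the SoS degree was obtained in~\cite{BGL17,RRS17}. For arbitrary tensors, degree-$q$ SoS achieves the ratio $(O(n)/q)^{d/2-1}$~\cite{BGGLT17}. Theorem~\ref{thm:cert} is about a different resource: it compares certificates by their behaviour under products, and ignores running time.

\subsection{Organization}
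Section~\ref{sec:prelim} fixes notation and lists the standard facts we use. Section~\ref{sec:overview} describes the two ingredients of the proof, their sources, and how they combine. Section~\ref{sec:sparse} proves a de Finetti theorem for sparse sets of sites. Theorems~\ref{thm:main} and~\ref{thm:cert} are proved in Section~\ref{sec:main}, and Theorems~\ref{thm:rep}--\ref{thm:chan} in Section~\ref{sec:cons}.

\section{Notation and Preliminaries}\label{sec:prelim}

\noindent\textbf{Tensors.}
All spaces are finite-dimensional and come with a fixed orthonormal basis. Inner products are linear in the second argument. An order-$d$ tensor is a vector $T\in V_1\otimes\dots\otimes V_d$, its \emph{legs} are the spaces $V_i$, and $\fro T$ is its Euclidean norm. If $T'$ has legs $V_i'$, then $T\otimes T'$ is the order-$d$ tensor with legs $V_i\otimes V_i'$. Using product vectors in each leg shows that
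\begin{equation}\label{eq:super}
\inj{T\otimes T'}\ \ge\ \inj T\inj{T'}.
\end{equation}
Padding the legs with zeros does not change the norm of any product.

\subsection{States and Entropies}

A \emph{state} is a positive semidefinite operator of trace one. The \emph{marginal} of a state or unit vector on some of its tensor factors is obtained by tracing out the others. We write $S$ for the von Neumann entropy and $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$ for the relative entropy. Conditional entropy and mutual information are
\[
S(X|Y)=S(XY)-S(Y),\qquad I(X:Y|Z)=S(X|Z)-S(X|YZ).
\]
The outcome of a measurement is a \emph{classical} system. Conditioning on it is the same as averaging over the outcomes. The fidelity is $F(\rho,\sigma)=\Tr(\sigma^{1/2}\rho\,\sigma^{1/2})^{1/2}$.

The following facts are standard; see~\cite{Wil17,Tom16}.

\begin{fact}\label{fact:ent}
\leavevmode
\begin{enumerate}
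\item (Strong subadditivity.) $S(X|YZ)\le S(X|Y)$. Also $I(X:Y)\le2\log\dim X$, and $I(X:Y|Z)\le\log\dim Y$ if $X$ and $Z$ are classical.
\item (Pinsker.) $\|\rho-\sigma\|_1^2\le2D(\rho\|\sigma)$. Measuring both states cannot increase $D(\rho\|\sigma)$.
\item (Alicki--Fannes~\cite{AF04}.) If two states on $XY$ have $\theta=\|\rho-\sigma\|_1\le1$, then their values of $S(X|Y)$ differ by at most $4\theta\log\dim X+2\eta(\theta)$, where $\eta$ is the binary entropy function.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:fid}
\leavevmode
\begin{enumerate}
\item $F(\rho,\sigma)\ge e^{-D(\rho\|\sigma)/2}$.
\item If $\rho\succeq p\rho'$ with $p\ge0$, then $F(\rho,\sigma)\ge\sqrt p\,F(\rho',\sigma)$.
\item (Uhlmann~\cite{Uhl76}.) Let $\dim Y\ge\dim X$, and let the unit vector $w\in X\otimes Y$ have marginal $\rho$ on $X$. For every state $\sigma$ on $X$ there is a unit vector $v\in X\otimes Y$ with marginal $\sigma$ on $X$ and $|\ip wv|=F(\rho,\sigma)$.
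\end{enumerate}
\end{fact}

\section{Overview of our Methods}\label{sec:overview}

The proof has two ingredients.

\medskip\noindent\textbf{Reflection.}
Split the factors of a product into two groups. The Cauchy--Schwarz inequality bounds any value of the product by the geometric mean of two values, in each of which one group is paired with its own conjugate. This is the familiar mechanism behind reflection positivity and Haagerup's Cauchy--Schwarz inequality (see~\cite{Pis96}). We keep track of one extra piece of information: the value for a group depends on the test vectors only through their marginals on that group.

\medskip\noindent\textbf{A de Finetti Theorem for Sparse Sets.}
Every state on many sites has a set $A$, containing a small constant fraction of the sites, on which its marginal has fidelity $e^{-\eps|A|}$ with a product state. No symmetry is assumed. The proof conditions on a few measured sites, as in correlation rounding~\cite{BRS11,RT12} and its quantum versions by Brand\~ao and Harrow~\cite{BH13,BH16}; see also~\cite{QR21}. We need $A$ to have linear size, so we add a comparison between three widely separated scales.

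\subsection{Overview of the Main Proof}

Normalize so that $\st T=1$, and let $\Lambda$ be the growth rate of products of copies of $T$ and $\ov T$. We must show that $\Lambda\le1$.

Take optimal vectors for a product of $r$ copies, where $r$ is large. Their value is $\Lambda^{r-o(r)}$. We modify the $d$ vectors one at a time, until all of them have exactly product marginals on a common set $A$ of copies. This costs a factor $e^{-d\eps|A|}$. Now we reflect. Because the marginals are products, the copies in $A$ contribute at most $1$ each. By the definition of $\Lambda$, the other copies contribute at most $\Lambda$ each. Hence
\[
\Lambda^{r-o(r)}\,e^{-d\eps|A|}\ \le\ \Lambda^{r-|A|}.
\]
Since $|A|$ is proportional to $r$, this forces $\Lambda\le e^{d\eps}$.

The density of $A$ is extremely small in terms of $n$ and $\eps$. Some dependence on $n$ is to be expected, since even the optimal de Finetti theorems for symmetric states have one~\cite{JWX26}. It does no harm here, because $r$ tends to infinity first, and the final inequality has no error term. Working at an extremal object, so that a tiny improvement is already a contradiction, is in the spirit of the proof of Marton's conjecture by Gowers, Green, Manners and Tao~\cite{GGMT25}.

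\section{Product Marginals on Sparse Sets}\label{sec:sparse}

A \emph{site} is a copy of $\C^n$, with $n\ge2$. In this section we prove the following.

\begin{theorem}\label{thm:sparse}
For every $n\ge2$ and $\eps>0$ there are $\delta=\delta(n,\eps)>0$ and $m_0=m_0(n,\eps)$ with the following property. For every state $\rho$ on $m\ge m_0$ sites, there are a set $A$ of sites with $\delta m\le|A|\le m/2$ and single-site states $(\tau_j)_{j\in A}$ such that the marginal $\rho_A$ satisfies
\[
F\Big(\rho_A,\ \bigotimes_{j\in A}\tau_j\Big)\ \ge\ e^{-\eps|A|}.
\]
\end{theorem}

\subsection{Measuring One Site}

Fix a measurement on $\C^n$ with $n^2$ outcomes, whose operators $E_y\succeq0$ sum to $I$ and span all $n\times n$ matrices. To obtain one, take a basis of positive semidefinite matrices and multiply each on both sides by the inverse square root of their sum. For a site $X$, let $M_X$ denote the outcome of this measurement on $X$.

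\begin{lemma}\label{lem:meas}
For every $n\ge2$ and $\eps>0$ there is a $K$ such that, for every system $Y$ and every state on $XY$ with $X=\C^n$,
\[
I(X:Y)\ \le\ \eps+K\cdot I(M_X:Y).
\]
\end{lemma}

\begin{proof}
Since the $E_y$ form a basis, there are matrices $Q_y$ with $Z=\sum_y\Tr(E_yZ)\,Q_y$ for every $n\times n$ matrix $Z$. Let $\kappa=\max_y\|Q_y\|_1$. By linearity, every operator $Z$ on $XY$ satisfies
\[
Z=\sum_yQ_y\otimes Z_y,\qquad Z_y=\Tr_X[(E_y\otimes I)Z].
\]
Take $Z=\rho_{XY}-\rho_X\otimes\rho_Y$. Then $\sum_y\|Z_y\|_1$ is the trace norm of the difference between the state of $M_XY$ and the product of its marginals. By Pinsker's inequality,
\[
\|Z\|_1\ \le\ \kappa\sum_y\|Z_y\|_1\ \le\ \kappa\sqrt{2I(M_X:Y)}.
\]
Now $I(X:Y)$ is the difference between the values of $S(X|Y)$ in $\rho_X\otimes\rho_Y$ and in $\rho_{XY}$. By the Alicki--Fannes inequality, there is $\gamma=\gamma(n,\eps)>0$ such that $I(M_X:Y)\le\gamma$ implies $I(X:Y)\le\eps$. If instead $I(M_X:Y)>\gamma$, we use $I(X:Y)\le2\log n$. So $K=2\log n/\gamma$ works.
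\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}

Let $K$ be given by Lemma~\ref{lem:meas}. Choose an integer $L\ge2$ with
\begin{equation}\label{eq:L}
\frac{(3K+2)\log n}{L}\ \le\ \eps,
\end{equation}
and set $R=3L^2$, $m_0=2R^L$ and $\delta=1/(4R^L)$.

Permute the $m$ sites by a uniformly random permutation $\pi$. Every entropy below is computed for the permuted state and then averaged over $\pi$. The averaged quantities obey the usual inequalities, and they do not change when the positions are relabelled. For a set $C$ of positions, $M_C$ is the list of outcomes obtained by measuring each site of $C$.

\paragraph{Choosing a scale.}
For $0\le t<m$ let $h(t)=S(M_j|M_C)$, where $|C|=t$ and $j\notin C$. The function $h$ is non-increasing and takes values in $[0,2\log n]$. Let $t_0=\lfloor m/(2R^L)\rfloor$, so that $t_0\ge\delta m$ and $R^Lt_0\le m/2$. By pigeonhole, one of the $L$ values $t\in\{t_0,Rt_0,\dots,R^{L-1}t_0\}$ satisfies
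\begin{equation}\label{eq:flat}
h(t)-h(Rt)\ \le\ \frac{2\log n}{L}.
\end{equation}
Fix disjoint sets of positions $C,A,G$ with
\[
|C|=t,\qquad|A|=Lt,\qquad|G|=L^2t.
\]
Their total size is at most $Rt\le m/2$. In particular $\delta m\le|A|\le m/2$.

\paragraph{One site against $A$.}
We measure the sites of $C$ and $G$ and leave those of $A$ unmeasured. By the chain rule,
\[
S(M_G|M_C)=\sum_{u=0}^{|G|-1}h(t+u)\ \ge\ |G|\,h(Rt).
\]
Fix $j\in G$. By symmetry, the chain rule and Fact~\ref{fact:ent}(1),
\begin{align*}
|G|\,S(M_j|A\,M_C)\ &\ge\ S(M_G|A\,M_C)\\
&=\ S(M_G|M_C)-I(M_G:A|M_C)\ \ge\ |G|\,h(Rt)-|A|\log n .
\end{align*}
Dividing by $|G|=L|A|$ and using~\eqref{eq:flat},
\[
I(M_j:A|M_C)\ =\ h(t)-S(M_j|A\,M_C)\ \le\ \frac{3\log n}{L}.
\]
Apply Lemma~\ref{lem:meas} to the state of site $j$ and the sites of $A$, given $\pi$ and the value of $M_C$, and average. For the unmeasured site $j$ this gives
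\begin{equation}\label{eq:one}
I(j:A|M_C)\ \le\ \eps+\frac{3K\log n}{L}.
\end{equation}

\paragraph{All of $A$.}
For $a\in A$ let $A_{<a}$ be the set of earlier positions of $A$. By the chain rule,
\[
\sum_{a\in A}S(a|M_C)-S(A|M_C)\ =\ \sum_{a\in A}I(a:A_{<a}|M_C).
\]
By symmetry, each term on the right equals $I(j:A_{<a}|M_C)$, which is at most $I(j:A|M_C)$. Also $S(M_C)\le2t\log n=2|A|\log n/L$. Combining these with~\eqref{eq:one} and~\eqref{eq:L},
\begin{equation}\label{eq:total}
S(M_C)+\sum_{a\in A}S(a|M_C)-S(A|M_C)\ \le\ 2\eps|A|.
\end{equation}

For a permutation $\pi$ and a value $y$ of $M_C$, let $p$ be the probability of $y$ given $\pi$. Let $\rho'$ be the state of $A$ given $\pi$ and $y$, and let $\tau$ be the product of the single-site marginals of $\rho'$. The left-hand side of~\eqref{eq:total} is the expectation of $\log(1/p)+D(\rho'\|\tau)$. Fix $\pi$ and $y$ for which this quantity is at most $2\eps|A|$, and identify $A$ with the corresponding set of original sites.

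The marginal $\rho_A$ is the average of the conditional states over all outcomes, so $\rho_A\succeq p\rho'$. By Fact~\ref{fact:fid},
\[
F(\rho_A,\tau)\ \ge\ \sqrt p\;e^{-D(\rho'\|\tau)/2}\ \ge\ e^{-\eps|A|}.
\]
This proves Theorem~\ref{thm:sparse}. \qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:cert}}\label{sec:main}

\subsection{Reflection}

For a tensor $T$ and states $\rho_1,\dots,\rho_d$ on its legs, define
\[
\beta_T(\rho_1,\dots,\rho_d):=\big\langle T,\ (\rho_1^{1/2}\otimes\dots\otimes\rho_d^{1/2})\,T\big\rangle\ \ge0 .
\]

\begin{lemma}\label{lem:reflect}
Let $T$ and $T'$ be order-$d$ tensors with legs $V_i$ and $V_i'$.
\begin{enumerate}
\item For all states $\rho_i$ on $V_i$, we have $\beta_T(\rho_1,\dots,\rho_d)\le\st T^2$.
\item Let $v_i\in V_i\otimes V_i'$ be unit vectors with marginals $\rho_i$ on $V_i$ and $\rho_i'$ on $V_i'$. Then
\[
|\ip{T\otimes T'}{v_1\otimes\dots\otimes v_d}|^2\ \le\ \beta_T(\rho_1,\dots,\rho_d)\,\beta_{T'}(\rho'_1,\dots,\rho'_d).
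\]
\item $\st T^2=\max\beta_T(\rho_1,\dots,\rho_d)$, where the maximum is over all states $\rho_i$ on $V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_i=\sum_as_{i,a}^2\,e_{i,a}e_{i,a}^*$ with $s_{i,a}\ge0$ and orthonormal $e_{i,a}$. For a tuple $\mathbf a=(a_1,\dots,a_d)$, put $s_{\mathbf a}=\prod_is_{i,a_i}$ and $e_{\mathbf a}=\bigotimes_ie_{i,a_i}$. Then
\[
\beta_T(\rho_1,\dots,\rho_d)=\sum_{\mathbf a}s_{\mathbf a}|\ip T{e_{\mathbf a}}|^2=\Big\langle T\otimes\ov T,\ \bigotimes_i\Big(\sum_as_{i,a}\,e_{i,a}\otimes\ov{e_{i,a}}\Big)\Big\rangle .
\]
The $d$ vectors on the right are unit vectors, which proves (1).

For (2), take Schmidt decompositions $v_i=\sum_as_{i,a}\,e_{i,a}\otimes f_{i,a}$. With $f_{\mathbf a}=\bigotimes_if_{i,a_i}$,
\[
\ip{T\otimes T'}{v_1\otimes\dots\otimes v_d}=\sum_{\mathbf a}s_{\mathbf a}\ip T{e_{\mathbf a}}\ip{T'}{f_{\mathbf a}} .
\]
The claim is the Cauchy--Schwarz inequality with weights $s_{\mathbf a}$.

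For (3), apply (2) with $T'=\ov T$ and optimal $v_i$. Since $\beta_{\ov T}(\rho_1',\dots,\rho_d')=\beta_T(\ov{\rho_1'},\dots,\ov{\rho_d'})$, we get $\st T^4\le(\max\beta_T)^2$. The reverse inequality is (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that the $T_j$ are nonzero, that all their legs equal $\C^n$ for some $n\ge2$, and, after scaling, that $\st{T_j}=1$. Let
\[
\mathcal F=\{T_1,\ov{T_1},\dots,T_N,\ov{T_N}\}.
\]
Every $U\in\mathcal F$ has $\st U=1$. Let $b_r$ be the largest value of $\inj{U_1\otimes\dots\otimes U_r}$ over $U_1,\dots,U_r\in\mathcal F$.

By~\eqref{eq:super} we have $b_{r+r'}\ge b_rb_{r'}$. Moreover $0<b_r\le(\max_j\fro{T_j})^r$. By Fekete's lemma there is a $\Lambda\in(0,\infty)$ with
\begin{equation}\label{eq:fekete}
b_r\le\Lambda^r\ \text{ for all }r,\qquad b_r^{1/r}\to\Lambda .
\end{equation}
It suffices to show that $\Lambda\le1$, since then $\inj{T_1\otimes\dots\otimes T_N}\le b_N\le1$.

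\paragraph{Parameters.}
Fix $\eps>0$. For $i=d,d-1,\dots,1$, in this order, define
\[
\eps_i=\eps\,\delta_{i+1}\cdots\delta_d,\qquad\delta_i=\delta(n,\eps_i),
\]
where $\delta(\cdot,\cdot)$ is from Theorem~\ref{thm:sparse} and $\eps_d=\eps$. Let $\delta_*=\delta_1\cdots\delta_d$. Take any $r$ with $\delta_*r\ge\max_im_0(n,\eps_i)$.

Choose $U=U_1\otimes\dots\otimes U_r$ with $\inj U=b_r$, and unit vectors $v_1,\dots,v_d$ attaining this value. Each $v_i$ lies in $(\C^n)^{\otimes r}$, so it has $r$ sites, one for each factor $U_j$. We call $|\ip U{v_1\otimes\dots\otimes v_d}|$ the \emph{current value}.

\paragraph{Making the marginals products.}
Set $A_0=[r]$. For $i=1,\dots,d$ we replace $v_i$ and define a set $A_i\subseteq A_{i-1}$, as follows.

With the other $d-1$ vectors fixed, the map
\[
z\ \mapsto\ \ip U{v_1\otimes\dots\otimes v_{i-1}\otimes z\otimes v_{i+1}\otimes\dots\otimes v_d}
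\]
is a linear functional. It equals $\mu\ip wz$ for a unit vector $w$ and a number $\mu$ that is at least the current value.

Apply Theorem~\ref{thm:sparse} with accuracy $\eps_i$ to the marginal of $w$ on $A_{i-1}$. This is allowed because, by induction, $|A_{i-1}|\ge\delta_1\cdots\delta_{i-1}r\ge\delta_*r$. We obtain $A_i\subseteq A_{i-1}$ with $\delta_i|A_{i-1}|\le|A_i|\le r/2$. We also obtain a product state $\bigotimes_{j\in A_i}\tau_{i,j}$ whose fidelity with the marginal of $w$ on $A_i$ is at least $e^{-\eps_i|A_i|}$.

Since $|A_i|\le r/2$, Uhlmann's theorem gives a unit vector $v\in(\C^n)^{\otimes r}$ whose marginal on $A_i$ is exactly this product state, with $|\ip wv|\ge e^{-\eps_i|A_i|}$. Replace $v_i$ by $v$. The new current value is at least $e^{-\eps_i|A_i|}$ times the old one.

Let $A=A_d$. Then $|A|\ge\delta_*r$. Also $|A|\ge\delta_{i+1}\cdots\delta_d|A_i|$, and therefore $\eps_i|A_i|\le\eps|A|$ for every $i$. After all $d$ replacements,
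\begin{equation}\label{eq:lower}
|\ip U{v_1\otimes\dots\otimes v_d}|\ \ge\ b_r\,e^{-d\eps|A|}.
\end{equation}
Since $A\subseteq A_i$, the marginal of $v_i$ on $A$ is $\rho_i=\bigotimes_{j\in A}\tau_{i,j}$.

\paragraph{Reflecting.}
Write $U=U_A\otimes U_{A^c}$, where $U_A=\bigotimes_{j\in A}U_j$. The square root of a product state is the product of the square roots. So Lemma~\ref{lem:reflect}(1) gives
\[
\beta_{U_A}(\rho_1,\dots,\rho_d)=\prod_{j\in A}\beta_{U_j}(\tau_{1,j},\dots,\tau_{d,j})\ \le\ 1 .
\]
The family $\mathcal F$ is closed under conjugation, so $U_{A^c}\otimes\ov{U_{A^c}}$ is a product of $2(r-|A|)$ of its members. By~\eqref{eq:fekete}, $\st{U_{A^c}}^2\le\Lambda^{2(r-|A|)}$. Parts (1) and (2) of Lemma~\ref{lem:reflect} now give
\begin{equation}\label{eq:upper}
|\ip U{v_1\otimes\dots\otimes v_d}|\ \le\ \Lambda^{r-|A|}.
\end{equation}

Comparing~\eqref{eq:lower} and~\eqref{eq:upper}, we get $(\Lambda e^{-d\eps})^{|A|}\le\Lambda^r/b_r$. Since $\Lambda^r/b_r\ge1$ and $|A|\ge\delta_*r$,
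\[
\Lambda e^{-d\eps}\ \le\ \big(\Lambda/b_r^{1/r}\big)^{1/\delta_*}.
\]
The number $\delta_*$ does not depend on $r$, so the right-hand side tends to $1$ as $r\to\infty$. Thus $\Lambda\le e^{d\eps}$ for every $\eps>0$, and $\Lambda\le1$. This proves the main inequality.

Applying it to the four tensors $S,T,\ov S,\ov T$ gives $\st{S\otimes T}^2\le\st S^2\st T^2$. The reverse inequality is~\eqref{eq:super}. If $T$ is real, then $\inj{T^{\otimes r}}\le\st T^{\,r}$ for all $r$, while~\eqref{eq:super} gives
\[
\inj{T^{\otimes2s}}\ge\st T^{\,2s},\qquad\inj{T^{\otimes(2s+1)}}\ge\st T^{\,2s}\inj T .
\]
The remaining claims follow. \qed

\subsection{Proof of Theorem~\ref{thm:cert}}

By~\eqref{eq:super} we have $\st T\ge\inj T$. Clearly $\st{\ov T}=\st T$, and $\st\cdot$ is multiplicative by Theorem~\ref{thm:main}. So it is a tensorizing certificate. Any tensorizing certificate $B$ satisfies $B(T)^2\ge B(T\otimes\ov T)\ge\inj{T\otimes\ov T}=\st T^2$.

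Taking $\rho_i=I/n$ in Lemma~\ref{lem:reflect}(1) gives $\st T^2\ge n^{-d/2}\fro T^2$.

For the upper bound, let $\rho_i$ be states and put $X_i=\rho_i^{1/2}$. Then $\fro{X_i}=1$ and $\Tr X_i\le\sqrt n$. Diagonalize $X_3\otimes\dots\otimes X_d$ in a basis of product vectors, with eigenvalues $z_k\ge0$. Contracting the last $d-2$ legs of $T$ with the $k$-th basis vector gives a matrix $W_k$ of operator norm at most $\inj T$. Therefore
\[
\beta_T(\rho_1,\dots,\rho_d)=\sum_kz_k\Tr\big(W_k^*X_1W_kX_2^{\top}\big)\ \le\ \inj T^2\sum_kz_k\ \le\ n^{d/2-1}\inj T^2 .
\]
By Lemma~\ref{lem:reflect}(3), $\st T\le n^{d/4-1/2}\inj T$.

A $\pm1$ tensor has $n^{-d/4}\fro T=n^{d/4}$. If it is random, its maximum over real unit vectors is $O_d(\sqrt n)$ with high probability~\cite{TS14}. Splitting each vector into real and imaginary parts shows that the complex maximum is at most $2^{d/2}$ times larger. So the two ends of the chain of inequalities differ by a factor $O_d(1)$. \qed

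\section{Unentangled Provers and Quantum Channels}\label{sec:cons}

\subsection{Proof of Theorem~\ref{thm:rep}}

For a positive semidefinite $M$ on $V_1\otimes\dots\otimes V_k$, define the order-$(k+1)$ tensor $T_M$ by
\[
\ip{T_M}{x_1\otimes\dots\otimes x_k\otimes y}=y^\top M^{1/2}(x_1\otimes\dots\otimes x_k).
\]
Maximizing over $y$ first shows that $\inj{T_M}^2=\hs(M)$. Moreover $T_{M\otimes M'}=T_M\otimes T_{M'}$ and $T_{\ov M}=\ov{T_M}$. So the first inequality of the theorem is Theorem~\ref{thm:main} applied to the tensors $T_{M_j}$.

Expanding $(M\otimes I-I\otimes\ov M)^2\succeq0$ gives
\[
M\otimes\ov M\ \preceq\ \tfrac12\big(M^2\otimes I+I\otimes\ov M^2\big).
\]
If a vector is a product across the $k$ parties, then its marginal on either copy is a product of $k$ states, and hence a mixture of product vectors. Since $\hs(\ov M^2)=\hs(M^2)$, it follows that $\hs(M\otimes\ov M)\le\hs(M^2)$. This is the second inequality. If $M\preceq I$, then $M^2\preceq M$, so $\hs(M^{\otimes N})\le s^{N/2}$.

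\paragraph{Threshold repetition.}
Let $Z$ be the number of accepting copies. Let $\theta\ge0$ and $G=I+(e^\theta-1)M$. Then $\E e^{\theta Z}$ is the expectation of $G^{\otimes N}$ in the provers' state. Since $M^2\preceq M$, we have $G^2\preceq I+(e^{2\theta}-1)M$. Hence, for every separable state,
\begin{equation}\label{eq:mgf}
\E e^{\theta Z}\ \le\ \hs(G^2)^{N/2}\ \le\ (1-s+se^{2\theta})^{N/2}.
\end{equation}
For $s\le a\le1$,
\begin{equation}\label{eq:legendre}
\sup_{\theta\ge0}\Big[\theta a-\tfrac12\log(1-s+se^{2\theta})\Big]=\tfrac12\kl(a\|s).
\end{equation}
Markov's inequality now bounds the probability of $Z\ge aN$ by $\exp(-\frac N2\kl(a\|s))$.

\paragraph{Optimality.}
This example is well known~\cite{VW01,GHP10}. Let $\Pi=\frac12(I-\mathrm{SWAP})$ be the projector onto the antisymmetric subspace of $\C^n\otimes\C^n$. It is real, and $\hs(\Pi)=\frac12$. For two copies, view the two provers' vectors as $n\times n$ matrices $P,Q$ of Frobenius norm one. The acceptance probability is
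\[
\tfrac14\big(1-\fro{P^*Q}^2-\fro{QP^*}^2+|\Tr P^*Q|^2\big).
\]
Both squared Frobenius norms are at least $|\Tr P^*Q|^2/n$, and $|\Tr P^*Q|\le1$. So the probability is at most $\frac{n-1}{2n}$, with equality for $P=Q=I/\sqrt n$. Therefore
\begin{equation}\label{eq:anti}
\hs(\Pi^{\otimes N})\ \le\ \Big(\frac{n-1}{2n}\Big)^{N/2},\qquad\text{with equality for even }N .
\end{equation}
Letting $n\to\infty$ shows that the exponent $\frac12$ cannot be increased. \qed

\subsection{Proof of Theorem~\ref{thm:ent}}

Let $t=\min_{\sigma\in\mathrm{Sep}}\frac12\|\rho-\sigma\|_1$. By the minimax theorem there is a test $0\preceq M\preceq I$ with $a-s=t$, where $a=\Tr\rho M$ and $s=\hs(M)$.

Let $\sigma$ be a separable state on $N$ copies. Apply the test to each copy, and let $Z$ count the acceptances. Measuring does not increase relative entropy. So the variational formula for classical relative entropy and~\eqref{eq:mgf} give, for every $\theta\ge0$,
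\[
D(\rho^{\otimes N}\|\sigma)\ \ge\ \theta\E_{\rho^{\otimes N}}Z-\log\E_\sigma e^{\theta Z}\ \ge\ N\Big[\theta a-\tfrac12\log(1-s+se^{2\theta})\Big].
\]
By~\eqref{eq:legendre} and Pinsker's inequality, $E_R^\infty(\rho)\ge\frac12\kl(a\|s)\ge t^2$.

Now consider $\alpha_n=\Pi/\Tr\Pi$. The test $\Pi^{\otimes N}$ accepts $\alpha_n^{\otimes N}$ with certainty. By~\eqref{eq:anti}, every separable $\sigma$ satisfies
\[
D(\alpha_n^{\otimes N}\|\sigma)\ \ge\ -\log\Tr\sigma\Pi^{\otimes N}\ \ge\ \frac N2\log\frac{2n}{n-1}.
\]
For the converse, take the optimal product vector for $\Pi\otimes\Pi$. Apply an independent Haar-random unitary $W\otimes W$ to each of the two copies, and average. The result $\sigma$ is separable. It is a mixture of the four products of normalized symmetric and antisymmetric projectors, and $\alpha_n\otimes\alpha_n$ has weight $\frac{n-1}{2n}$ in it. Hence $D(\alpha_n^{\otimes2}\|\sigma)=\log\frac{2n}{n-1}$. Tensor powers of $\sigma$ give the matching upper bound. \qed

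\subsection{Proof of Theorem~\ref{thm:chan}}

Let $K(v)=\sum_av_aK_a$ be a linear map from a Hilbert space to a space of matrices. Let $\|K\|_{2\to q}$ be the maximum of the Schatten norm $\|K(v)\|_q$ over unit vectors $v$. Let $\ov K$ be the map defined by the matrices $\ov{K_a}$. The next lemma needs no positivity or isometry assumption.

\begin{lemma}\label{lem:schatten}
If $q\ge2$ is an even integer or $q=\infty$, then all such maps $K^{(1)},\dots,K^{(N)}$ satisfy
\[
\|K^{(1)}\otimes\dots\otimes K^{(N)}\|_{2\to q}\ \le\ \prod_j\big\|K^{(j)}\otimes\ov{K^{(j)}}\big\|_{2\to q}^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $q=2p$. Define the order-$q$ tensor $T_K$ by
\[
\ip{T_K}{v_1\otimes w_1\otimes\dots\otimes v_p\otimes w_p}=\Tr\big[K(v_1)K(\ov{w_1})^*\cdots K(v_p)K(\ov{w_p})^*\big].
\]
The right-hand side is linear in each argument. H\"older's inequality gives $\inj{T_K}\le\|K\|_{2\to q}^q$, and equality follows by taking all $v_i$ and $\ov{w_i}$ to be the same maximizer. Moreover $T_{K\otimes K'}=T_K\otimes T_{K'}$ and $T_{\ov K}=\ov{T_K}$. So the claim follows from Theorem~\ref{thm:main}. The case $q=\infty$ follows by taking a limit.
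\end{proof}

By Stinespring's theorem, every channel can be written as $\Phi(vv^*)=K(v)K(v)^*$, where $K$ is an isometry into matrices with the Frobenius norm. Products and conjugates of channels correspond to products and conjugates of these isometries. The minimum output entropy is attained on a pure input, so
\[
H_p(\Phi)=-\frac{2p}{p-1}\log\|K\|_{2\to2p},
\]
where the prefactor is $2$ for $p=\infty$. Lemma~\ref{lem:schatten} therefore gives the first inequality of the theorem.

For the second, let $K'$ be any isometry of this kind and let $v$ be a unit vector. Then $(K\otimes K')(v)$ is a block matrix $Z$ with blocks $Z_{ij}=K(v_{ij})$, where the vectors $v_{ij}$ are the components of $(\mathrm{id}\otimes K')v$. In particular $\sum_{ij}\|v_{ij}\|^2=1$.

A row of blocks satisfies
\[
\big\|[\,Y_1\ Y_2\ \cdots\,]\big\|_{2p}^2=\Big\|\sum_jY_jY_j^*\Big\|_p\ \le\ \sum_j\|Y_j\|_{2p}^2,
\]
and the same bound holds for a column. Hence $\|Z\|_{2p}^2\le\sum_{ij}\|Z_{ij}\|_{2p}^2\le\|K\|_{2\to2p}^2$. Taking $K'=\ov K$ gives $H_p(\Phi\otimes\ov\Phi)\ge H_p(\Phi)$.

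Applying the first inequality to the list $\Phi_1,\ov{\Phi_1},\dots,\Phi_N,\ov{\Phi_N}$ gives
\[
H_p\Big(\bigotimes_j\big(\Phi_j\otimes\ov{\Phi_j}\big)\Big)\ \ge\ \sum_jH_p(\Phi_j\otimes\ov{\Phi_j}).
\]
Product inputs give the reverse inequality, which proves additivity.

Finally, for real $p>1$, the R\'enyi entropies of any state satisfy $H_p\ge H_\infty\ge\frac{p-1}pH_p$. So the case $p=\infty$ gives
\[
H_p(\Phi_1\otimes\dots\otimes\Phi_N)\ \ge\ \frac12\sum_jH_\infty(\Phi_j)\ \ge\ \frac{p-1}{2p}\sum_jH_p(\Phi_j).
\]
This completes the proof of Theorem~\ref{thm:chan}. \qed

\end{document}
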